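\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\Perv}{\mathrm{Perv}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\gen}{\rightsquigarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
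\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Vanishing categories and perverse schobers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a complex manifold $X$ and a Lagrangian subvariety $\Lambda\subset T^*X$ we construct a constructible stack on $\Lambda$, the stack of microlocal perverse schobers. Along the zero section it defines perverse schobers, the categorical perverse sheaves proposed by Kapranov and Schechtman, in every dimension and with arbitrary singularities. A section attaches a stable category to each germ of a function with an isolated critical point, and a semiorthogonal decomposition to each Morsification. We prove that these data are locally the same as one semiorthogonal decomposition fixed by the braid monodromy of one function, which may be chosen at will. It follows that the categorified Gelfand--MacPherson--Vilonen construction is invariant under all contact transformations. For the Radon transform of plane curves this was conjectured by Okitani.
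\end{abstract}

\maketitle

\section{Introduction}

The model for this paper is Deligne's description of the simplest perverse sheaves.

\begin{theorem}
Perverse sheaves on a disk that are locally constant away from the origin are equivalent to pairs of linear maps $u:\Phi\to\Psi$, $v:\Psi\to\Phi$ with $1-uv$ invertible.
\end{theorem}

The disk can be replaced by any complex manifold. On curves and on a few special spaces, the vector spaces can be replaced by categories. Here we make both replacements at once.

\subsection{Perverse sheaves and braids}

MacPherson and Vilonen \cite{MV} described perverse sheaves by linear algebra, one stratum at a time. Treumann \cite{Tr} organized the passage from local to global: perverse sheaves form a constructible stack, and such stacks are representations of exit paths. (See \cite[Appendix A]{Lu} for the $\infty$-categorical theory.)

Gelfand, MacPherson and Vilonen \cite{GMV1,GMV2} gave a local description on the characteristic variety $\Lambda$. A contact transformation takes a germ of $\Lambda$ to the conormal variety of a hypersurface $H\subset\C^n\times\C$ that is finite over $\C^n$. The fibers of $H$ are finite subsets of $\C$, which braid as the base point moves. A microlocal perverse sheaf is a collection of vector spaces and maps invariant under these braids. Different contact transformations give different braids, on different numbers of strands. The answers agree because they all describe the same sheaves.

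\subsection{Perverse schobers}

Kapranov and Schechtman \cite{KS} proposed a theory of \emph{perverse schobers}, in which vector spaces become stable categories and Deligne's diagrams become spherical functors. There is no derived category in which to look for these objects. They have been defined case by case, for example on Riemann surfaces \cite{KS,Do}, for real hyperplane arrangements \cite{BKS}, and on symmetric powers of a line \cite{DW}. A general definition has been missing.

Okitani \cite{Ok} recently categorified the local construction of \cite{GMV2}. He pointed out that, with no sheaves to appeal to, its contact invariance has to be proved directly. He conjectured invariance under the Radon transform for germs of plane curves \cite[Conjecture 1.8]{Ok}, and proved it on objects for the curves $y^m=x^n$.

\subsection{Vanishing categories}

Let $\Lambda\subset T^*X$ be a closed Lagrangian subvariety and let $p\in\Lambda$. Call a holomorphic germ $f$ \emph{isolated} at $p$ if $p$ is an isolated point of $\mathrm{graph}(df)\cap\Lambda$. Let $\ell$ be a local primitive of the Liouville form on $\Lambda$; if $\Lambda$ is conic we take $\ell=0$. For a small generic linear function $\eta$, the graph of $d(f+\eta)$ meets $\Lambda$ in some number $m$ of points near $p$, and $f+\eta-\ell$ takes distinct values at them. As $\eta$ varies these values trace out a subgroup $G(\Lambda,f)$ of the braid group $\Br_m$.

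Braids act on semiorthogonal decompositions by mutation. Let $\bS(\Lambda,f)$ be the $\infty$-category of stable categories with a decomposition
$$\cC=\langle\Phi_1,\ldots,\Phi_m\rangle$$
that admits all mutations and is fixed by $G(\Lambda,f)$. Morphisms are exact functors that preserve all the mutated decompositions. We think of $\cC$ as the category of vanishing cycles of $f$.

\begin{maintheorem}[Theorem \ref{final}]
Let $X$ be a complex manifold and $\Lambda\subset T^*X$ a closed Lagrangian subvariety. There is a canonical constructible stack $\Sch_\Lambda$ on $\Lambda$ with the following properties.
\begin{enumerate}
\item For every $p\in\Lambda$ and \emph{every} germ $f$ isolated at $p$, the stalk of $\Sch_\Lambda$ at $p$ is equivalent to $\bS(\Lambda,f)$.
\item If $\Lambda$ is conic and contains the zero section $X$, then the Grothendieck group defines a morphism from $\Sch_\Lambda|_X$ to the stack of perverse sheaves with singular support in $\Lambda$.
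\end{enumerate}
\end{maintheorem}

We call the sections of $\Sch_\Lambda|_X$ \emph{perverse schobers} on $X$. Notice that $m$ is unbounded as $f$ varies.

\begin{example}
Let $X=\C$ and let $\Lambda$ be the union of the zero section and $T_0^*\C$. For $f=x^2/2$ the values are $0$ and $-\eta^2/2$, so $G(\Lambda,f)$ is generated by the fourth power of the generator of $\Br_2$. Decompositions of period four are the same as spherical functors \cite{HLS,DKSS}. We recover the definition of \cite{KS}.
\end{example}

\begin{example}
Let $\Lambda$ be the zero section. A Morse function has $m=1$, so the stalk is the $\infty$-category of all stable categories. Now let $f$ be any isolated singularity, of Milnor number $\mu$. The theorem says that a category with a decomposition fixed by $G(\Lambda,f)\subset\Br_\mu$ is determined by one of its $\mu$ components, and that this component is arbitrary. Thus braid monodromy alone produces a category with the formal properties of the Fukaya--Seidel category of $f$.
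\end{example}

\begin{example}
Let $\Lambda$ be the union of the conormal bundles to the flats of any central arrangement of complex hyperplanes. Take for $f$ a quadratic form that is nondegenerate on each flat. A germ of a perverse schober is then a category with one component for each flat. The decomposition must be fixed by the pure braids traced out by the critical values of $f+\eta$ on the flats.
\end{example}

The theorem implies contact invariance in all dimensions, and Okitani's conjecture in particular; see corollary \ref{contact}. We do not compare our definition with those of \cite{BKS,DW} or with Floer theory.

The proof has two main steps. The first (section \ref{sec-prop}) shows that a decomposition fixed by the braids of linear perturbations of $f$ is fixed by the braids of all perturbations, although these generally form a larger group. Its proof adapts the matching cycles and suspension of Seidel \cite{Se}; suspension is related to the Radon transform in \cite{Ok}. The second step (section \ref{sec-ind}) compares functions with different $m$ by placing them in the deformations of one function $f(x)+\sum y_j^k$. The idea of using all test functions at once comes from the Morse systems of \cite{GMV2}.

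\subsection{Notation and conventions}

Varieties are reduced and complex analytic, and $n=\dim X$. Script letters $\cC,\cD,\cF$ denote stable $\infty$-categories, which we just call categories. ``Decomposition'' means semiorthogonal decomposition. The facts we need about mutations and spherical functors are in appendix \ref{app}.

A stack is a sheaf of $\infty$-categories. Our spaces are locally finite-dimensional polyhedra, so equivalences of stacks can be checked on stalks. A stack is \emph{constructible} if, near each point, it is locally constant on the strata of a complex analytic stratification. Perverse sheaves have integer coefficients and no finiteness condition on stalks.

\section{Stokes families}

In this section we restate braid invariance geometrically, and compute it in two basic situations. Stokes structures on categories appear, in other forms, in \cite{KSS,Ok}.

\subsection{Stokes structures}

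Let $A\subset\C$ have $m$ points. A \emph{path} is an embedded arc from $+\infty$ to a point of $A$ that avoids the rest of $A$, taken up to isotopy. A \emph{distinguished system} consists of $m$ disjoint paths, numbered from bottom to top. The group $\Br_m$ acts simply transitively on distinguished systems by Hurwitz moves.

\begin{definition}
A \emph{Stokes structure} on $\cC$ with spectrum $A$ assigns a subcategory $\Phi_\gamma\subset\cC$ to each path $\gamma$, so that every distinguished system gives a decomposition of $\cC$. A morphism is an exact functor that preserves each $\Phi_\gamma$.
\end{definition}

A Hurwitz move changes only one path, so it acts as a mutation. Any two systems containing $\gamma$ are related by moves that retain $\gamma$. Hence, once a system is chosen, a Stokes structure is the same as a mutable decomposition of length $m$. We will use the following properties of mutations.
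\begin{enumerate}
\item[(S1)] Let $D$ be a disk whose boundary avoids $A$, joined to $+\infty$ by an arc, its \emph{tail}. The paths that follow the tail and then stay in $D$ span a subcategory, the \emph{cluster} of $D$. It has a Stokes structure with spectrum $A\cap D$. If disjoint disks cover $A$, their clusters form a Stokes structure with one point for each disk, the \emph{coarsening}.
\item[(S2)] The full twist acts by $\Phi_\gamma\mapsto\Phi_\gamma^{\perp\perp}$.
\item[(S3)] A morphism preserves the iterated orthogonals of $\Phi_\gamma$, so it commutes with the adjoints of $\Phi_\gamma\hookrightarrow\cC$. In particular it is an equivalence if it is so on the components of one decomposition.
\end{enumerate}

\subsection{Families}

A \emph{spectrum} over a connected complex manifold $B$ is a hypersurface $H\subset B\times\C$ that is finite over $B$. We write $t$ for the coordinate on $\C$.

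\begin{definition}
A \emph{Stokes family} with spectrum $H$ is a category $\cC$ with a locally constant family of Stokes structures, with spectra $H_b$, for $b$ outside the discriminant of $H$. These form an $\infty$-category $\bS(H)$. We use the same notation for germs.
\end{definition}

Equivalently, it is a mutable decomposition fixed by the braid monodromy of $H$. A Stokes family is determined by its value at one point, and it is enough to give it outside any nowhere dense analytic subset. It can be pulled back along any map whose image is not contained in the discriminant. Adding a function of $b$ to $t$ does not change $\bS(H)$.

\begin{lemma}\label{orth}
Let $H=H_1\cup\dots\cup H_r$ be a germ of a spectrum at $(0,0)$. Suppose that $t=\xi_i(b)+o(|b|)$ on $H_i$, for distinct covectors $\xi_i$. Then every object of $\bS(H)$ is an orthogonal direct sum of objects of the $\bS(H_i)$.
\end{lemma}

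\begin{proof}
Let $b$ run around a small circle in a generic line through $0$. The points of $H_i$ stay in disjoint disks centered at $\xi_i(b)$, and the disks make a full twist. So by (S2) their clusters satisfy $\cC_i^{\perp\perp}=\cC_i$. This means that $\cC=\bigoplus\cC_i$ is an orthogonal sum. The property that components ending on $H_i$ lie in $\cC_i$ is preserved by mutation, and mutations between different summands are trivial.
\end{proof}

\subsection{Adding a power of a new variable}

Let $H$ be a germ of a spectrum at $(0,0)$, let $k\geq3$ and put $r=k-1$. Let $H^{(k)}$ be the spectrum over $B\times\C$ whose fiber at $(b,a)$ consists of the sums $t+c$, where $t\in H_b$ and $c$ is a critical value of $y^k-ay$. Near a point $(0,a)$ with $a\neq0$ it consists of $r$ translates of $H$.

\begin{proposition}\label{power}
Passing to the cluster of one of these translates is an equivalence $\bS(H^{(k)})\to\bS(H)$.
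\end{proposition}

\begin{proof}
\emph{Step 1: the case where $B$ is a point.} (On objects this case is in \cite{Ok}, and for $k=3$ in \cite{DKS}.) The critical values form a regular $r$-gon. It turns through $r+1$ steps of angle $2\pi/r$ when $a$ goes around $0$. For a suitable system and direction, one step changes $\langle\Phi_1,\ldots,\Phi_r\rangle$ to $\langle\Phi_2,\ldots,\Phi_{r+1}\rangle$, where $\Phi_{r+1}$ is a mutation of $\Phi_1$. So a Stokes family is a sequence $(\Phi_j)_{j\in\Z/(r+1)}$ in which any $r$ consecutive terms form a mutable decomposition. Call this a \emph{helix}. In a helix,
$$\Hom(\Phi_i,\Phi_j)=0\quad\text{unless } j=i\text{ or }j=i+1.$$

The category $\cC^{[r]}=\Fun(1\to\dots\to r,\cC)$ has a helix, in which $\Phi_0$ consists of the constant functors and $\Phi_j$ of the functors concentrated at $j$. We claim that $\cC\mapsto\cC^{[r]}$ is inverse to $\cD\mapsto\Phi_0$.

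Given a helix on $\cD$, let $\iota_j:\Phi_0\to\cD$ send $x$ to its projection to $\langle\Phi_1,\ldots,\Phi_j\rangle$. The fiber of $x\to\iota_jx$ lies in $\langle\Phi_{j+1},\ldots,\Phi_r\rangle$. By lemma \ref{mutable} the $\iota_j$ have left adjoints, and these form a functor
$$R=(\iota_1^L\to\dots\to\iota_r^L):\cD\to\Phi_0^{[r]}.$$
The displayed vanishing gives $\Hom(y,\iota_jx)=0$ for $y\in\Phi_i$ with $i\neq0,j$. It also gives $\Hom(y,\iota_jx)=\Hom(y,x)$ for $y\in\Phi_0$. So $R$ is a morphism of helices and is the identity on $\Phi_0$. Morphisms commute with the mutation equivalences $\Phi_j\simeq\Phi_{j+r}=\Phi_{j-1}$, so $R$ is an equivalence on each $\Phi_j$. By (S3) it is an equivalence, natural in $\cD$.

\emph{Step 2: products.} The components of the Stokes structures on $\cC^{[r]}$ have the form $e_\gamma\otimes\cC$. Here $e_\gamma$ is an exceptional diagram of finite spectra, unique up to shift, and
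$$\Hom(e\otimes x,e'\otimes x')=\Hom(e,e')\otimes\Hom(x,x').$$
Let $\cC\in\bS(H)$. For generic $(b,a)$ let $\Phi_i$ and $e_j$ be attached to the horizontal paths ending at $t_i$ and $c_j$. The subcategories $e_j\otimes\Phi_i$, ordered by $\im(t_i+c_j)$, form a decomposition of $\cC^{[r]}$. It is mutable by lemma \ref{mutable}.

Let the $t_i$ and $c_j$ move generically. When two $t_i$, or two $c_j$, exchange heights, the decomposition changes by the corresponding mutations of adjacent pairs. When $t_i+c_j$ and $t_{i'}+c_{j'}$ exchange heights with $i\neq i'$ and $j\neq j'$, the numbers $\im(t_i-t_{i'})$ and $\im(c_j-c_{j'})$ have opposite signs. The two components are then orthogonal, and transposing them is again the mutation. So we have made $\cC^{[r]}$ into an object of $\bS(H^{(k)})$.

\emph{Step 3.} Let $\cD\in\bS(H^{(k)})$. Coarsening at $|b|\ll|a|^{k/r}$ gives a helix, so $\cD=\cC^{[r]}$. Each term $\Phi_j\simeq\cC$ of the helix carries a Stokes family $\sigma_j$ with spectrum $H$. A loop of $a$ returns each $\sigma_j$ to itself. A step of the helix carries $\sigma_j$ to $\sigma_{j+r}=\sigma_{j-1}$ by the mutation equivalence, which is a shift of $\cC$. So the $\sigma_j$ are all equal. Thus $\cD$ agrees with the product of step 2 at one point, and hence everywhere. By step 1 every morphism of products has the form $G^{[r]}$, and $G^{[r]}$ is a morphism exactly when $G$ is.
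\end{proof}

\section{The stack of a test family}

In this section we attach a constructible stack to any sufficiently rich family of functions on $X$. The stack lives on the critical set of the family.

\subsection{Test families}

\begin{definition}
A \emph{test family} is a holomorphic function $f(b,x)=f_b(x)$ on an open subset of $B\times X$, such that $x\mapsto\partial_bf(b,x)$ is an injective immersion for each $b$. A \emph{map} of test families is a holomorphic map $B'\to B$ under which one is the pullback of the other.
\end{definition}

The \emph{critical set} $\Sigma$ consists of the pairs $(b,x)$ for which $df_b(x)\in\Lambda$ and $f_b$ is isolated there. It has projections $\pi:\Sigma\to B$ and $\rho:\Sigma\to\Lambda$. The map $(b,x)\mapsto df_b(x)$ is a submersion, so $\rho$ is locally the projection from a product with a ball. Near each point $\pi$ is finite and open, and its degree is the intersection multiplicity of $\mathrm{graph}(df_b)$ with $\Lambda$.

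The Liouville form has continuous local primitives $\ell$ on $\Lambda$, by Stokes' theorem and local contractibility. Put $t=f-\ell$. Then $dt=\partial_bf$ on $\Sigma$. Thus \emph{$t$ has different differentials at different points of a fiber of $\pi$}. Differences of values of $t$ in a fiber are symplectic areas. So a symplectomorphism of germs that carries $\Lambda$ and the graphs of the $df_b$ to data of the same kind changes $t$ only by a function of $b$.

\subsection{Patches}

A \emph{patch} is a connected open set $V\subset\Sigma$ on which $t$ is single-valued, which is finite over $\pi(V)$, and which has at least one fiber consisting of a single point. Patches form a basis of $\Sigma$. The image of $(\pi,t)$ is a spectrum over $\pi(V)$, and we write $\bS(V)$ for its Stokes families.

Call $b$ \emph{generic} if it is outside the discriminant and the points of $t(V_b)$ have distinct heights, that is, imaginary parts. For $K\subset V_b$, let $\cC(K)$ be spanned by the components of the horizontal paths ending in $t(K)$.

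Restricting to a smaller patch means discarding some components. To do this coherently we use subquotients. Consider a map of test families, possibly the identity, and patches $V'\subset\Sigma'$ and $V\subset\Sigma$ with $V'$ mapping into $V$. Put $U'=\pi(V')$, so that $V'$ is a component of $V\times_BU'$.

\begin{definition}
An \emph{arrow} $V'\to V$ is a union $K$ of other components of $V\times_BU'$ such that the following hold for every $\cC\in\bS(V)$.
\begin{enumerate}
\item The subcategories $\cN=\cC(K_b)$ and $\cM=\cC(K_b\cup V'_b)$ are independent of the generic point $b\in U'$.
\item The images in $\cM/\cN$ of the horizontal components of $V'_b$ are the horizontal components of a Stokes family on $V'$.
\end{enumerate}
\end{definition}

An arrow defines a functor $\bS(V)\to\bS(V')$. Arrows compose by taking unions.

\begin{lemma}\label{arrows}
\begin{enumerate}
\item If $q\in\Sigma'$ maps into $V$, then every small enough patch around $q$ has an arrow to $V$.
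\item Arrows $V'\to V$ are closed under intersection. An inclusion of arrows induces an equivalence of the quotients $\cM/\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $K$ consist of the components through those points of the fiber of $q$ whose values lie on $t(q)+\R_{>0}$. Let $\cC_1$ be the cluster of a thin strip around the closed ray. The cluster of the same strip, shortened to exclude $t(q)$, is $\cN$. Both are constant for $b$ near $\pi(q)$.

Moving a path across a point of $t(K_b)$ mutates its component through a component of $\cN$, which does not change its image in $\cC_1/\cN$. So $\cC_1/\cN$, with its horizontal components, is identified with the cluster of a small disk around $t(q)$. By lemma \ref{orth} it has an orthogonal summand belonging to $q$. The preimage of this summand is $\cM$.

(2) Let $V'_{b_0}$ be a single point. The other points of $V$ over $b_0$ have different differentials $dt$. So if we move slightly from $b_0$ in a generic direction, we reach a generic $b$ where $V'_b$ is an interval for the order by height. At this $b$ the functor $\cC(V'_b)\to\cM/\cN$ is an equivalence for every $K$ satisfying condition (1) of the definition. That condition is preserved by intersections, and both claims follow.
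\end{proof}

Thus the arrows $V'\to V$ form a poset that is empty or contractible. Consequently $V\mapsto\bS(V)$ is a contravariant functor on the set of patches, ordered by the existence of an arrow. In detail, arrows and their inclusions act strictly on pairs $\cN\subset\cM$ equipped with a Stokes family on $\cM/\cN$. The $\infty$-category $\bS(V)$ is the reflective localization of such pairs given by $(\cN,\cM)\mapsto\cM/\cN$, and inclusions of arrows become invertible in it.

\begin{definition}
The stack $\cS_\Sigma$ is the sheafification of $O\mapsto\varinjlim_{V\supset O}\bS(V)$.
\end{definition}

By lemma \ref{arrows}(1) the patches containing $q$ form a cofiltered poset. So the stalk $\cS_q$ consists of the germs of Stokes families whose spectrum is the image of the germ $(\Sigma,q)$. For the family $f+\eta$ of the introduction it is $\bS(\Lambda,f)$.

Given a poset of test families, we apply the same construction to all their patches together. This makes the $\cS_\Sigma$ into a diagram of stacks, with a morphism $\cS_\Sigma|_{\Sigma'}\to\cS_{\Sigma'}$ for each map. On stalks this is pullback of Stokes families.

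\begin{proposition}\label{constr}
The stack $\cS_\Sigma$ is constructible. Each $q\in\Sigma$ lies in arbitrarily small patches $V$ with $\bS(V)\simeq\cS_q$.
\end{proposition}

\begin{proof}
Choose a Whitney stratification of the base of a patch, compatible with the discriminant, such that the patch is a covering space over each stratum. Let $U$ be a small conical neighborhood of $\pi(q)$ and let $V$ be the component over $U$ that contains $q$. Then $V$ has one point over each point of the central stratum. If $U'\subset U$ is a small conical neighborhood of such a point, then $U'\to U$ is a homotopy equivalence on complements of the discriminant. So $\bS(V)\to\bS(V|_{U'})$ is an equivalence.
\end{proof}

In particular there is a functor $\cS_q\simeq\bS(V)\to\cS_{q'}$ for each $q'$ near $q$. We denote it by $q\gen q'$. If $q''$ is close enough to $q'$, the composite $q\gen q'\gen q''$ is $q\gen q''$.

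\section{Propagation}\label{sec-prop}

In this section we prove that enlarging a test family imposes no new conditions.

\begin{theorem}\label{propagation}
For every map of test families, $\cS_\Sigma|_{\Sigma'}\to\cS_{\Sigma'}$ is an equivalence.
\end{theorem}

We first treat one special deformation and then reduce to it.

\subsection{The quadratic flow}

Consider a spectrum over $P\times B$, where $P\subset\C^n$ is a polydisk with coordinate $y$. Suppose that $\eta=\partial_yt$ is bounded. For $\tau\in\C$ put
$$\Theta_\tau(y,\eta,t)=(y+\tau\eta,\ \eta,\ t+\tau\,\eta\cdot\eta/2).$$
Let $P'\Subset P$ be a smaller polydisk. For small $\tau_0$, applying $\Theta_\tau$ and forgetting $\eta$ gives a spectrum of the same degree over $P'\times\{|\tau|<\tau_0\}\times B$. At $\tau=0$ it is the original one.

\begin{proposition}\label{flow}
There is a $\tau_0>0$, depending only on $P'$ and $P$, with the following property. If $|t|\leq1$ and all $|\eta_j|\leq1$, then every Stokes family over $P\times B$ extends, after restriction to $P'\times B$, to this spectrum over $P'\times\{|\tau|<\tau_0\}\times B$.
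\end{proposition}

\begin{proof}
We may flow in one coordinate at a time, rescaling $t$ if necessary, so assume $n=1$. We may also assume that $B$ is a point. Indeed, we can discard those $b$ for which $P\times\{b\}$ lies in the discriminant. For any other $b$ the extension is obtained by continuation along paths from $\tau=0$, so it is locally constant in $b$.

So let $H\subset P\times\C$ be a curve, of degree $m$ over $P$, and let $\sigma$ be a Stokes family on $\cC$ with spectrum $H$. By lemma \ref{lift}, $\sigma$ is a direct summand of a family whose decompositions are all directed over one functor $S:\cC\to\Psi$. If that family extends, so does $\sigma$. We therefore assume that $S$ is given.

\emph{Step 1: lassos.} We use $t=4$ in place of $+\infty$. A \emph{lasso} is a homotopy class of paths in $P\times\C$ that start on $\{t=4\}$ and avoid $H$ until they end transversally at a smooth point of $H$. Lassos form a quandle: $\gamma*\gamma'$ is $\gamma'$ preceded by the meridian of $\gamma$. We orient meridians so that Hurwitz moves read $(\gamma,\gamma')\mapsto(\gamma*\gamma',\gamma)$.

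By the Zariski--van Kampen argument, this quandle is generated by a distinguished system in a generic vertical line, subject to invariance under braid monodromy. (A generic homotopy of lassos crosses the special vertical lines only away from $H$.) The braid monodromy fixes $\sigma$, and hence fixes its tuple of spherical functors. By lemma \ref{directed} we get a map of quandles
$$\gamma\mapsto F_\gamma\in\Sph(\Psi)$$
such that $F_\gamma=S|_{\Phi_\gamma}$ for every path $\gamma$ in a generic vertical line.

\emph{Step 2: parabolas.} Let $\widetilde D$ be the universal cover of $\{0<|\tau|<\tau_0\}$, and put $W=P'\times\widetilde D\times\{|c|\leq3\}$. For $\omega=(x,\tau,c)\in W$ consider
$$C_\omega=\{(y,t): |t|\leq4,\ t+(y-x)^2/2\tau=c\}.$$
Choose $\tau_0<1$ so small that $C_\omega\subset P\times\C$. In the coordinate $w=(y-x)/\sqrt{2\tau}$ we have $t=c-w^2$. So $C_\omega$ is a disk, doubly covering $\{|t|\leq4\}$, and it has the boundary point $w=\sqrt{c-4}$ on $\{t=4\}$.

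The disk $C_\omega$ meets $H$ in $2m$ points counted with multiplicity. They are distinct outside two hypersurfaces of $W$. The first is the closure $H'$ of the locus of tangency. This is the new spectrum $x=y+\tau\eta$, $c=t+\tau\eta^2/2$, and it does not meet $\{c=3\}$. The second is the locus $Z$ where $C_\omega$ contains a singular point of $H$. They have no common component: on both of them $\partial c/\partial x=(x-y)/\tau$ determines the point of $H$ in question.

Choose a base point $\omega_0=(x_0,\tau,3)$, with $x_0$ outside the discriminant of $H$ and $\tau$ very small. Then $C_{\omega_0}$ lies over a neighborhood of $x_0$ on which $H$ is topologically a product. A distinguished system in the line $y=x_0$, drawn so as to begin along the segment from $4$ to $3$, has one lift to each half of $C_{\omega_0}$. The two lifts form a distinguished system of $2m$ paths, whose tuple of spherical functors is the original tuple repeated twice.

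Let
$$\cF=\{(a,a',\phi): a,a'\in\cC,\ \phi:Sa\to Sa'\},\qquad S_\cF(a,a',\phi)=\fib(\phi).$$
Then $\cF=\langle\cC,\cC\rangle$. Decomposing both copies by $\sigma(x_0)$ gives a decomposition that is directed over $S_\cF$ and has the repeated tuple. It defines a Stokes structure on $\cF$ for the finite subset $C_{\omega_0}\cap H$ of the disk $C_{\omega_0}$. Continue this structure along paths in $W-(H'\cup Z)$. By lemma \ref{directed}, every decomposition obtained is directed, and the component of a path $\delta$ in $C_\omega$ has the spherical functor $F_\delta$.

\emph{Step 3: no branch of this structure has monodromy around $Z$.} At a generic point of $Z$ the parabola contains one singular point $s$. It is transverse to the tangent cone at $s$, and to $H$ elsewhere. A small loop around $Z$ moves the $k$ intersection points near $s$ by a braid $\beta\in\Br_k$. Reach these points by consecutive paths with a common tail.

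By lemma \ref{directed}(1), whether $\beta$ fixes the decomposition depends only on the $k$ spherical functors of these paths. Replacing the tail by any other route from $\{t=4\}$ composes all $k$ functors with one autoequivalence of $\Psi$, and does not change the answer. So the answer depends only on the germ at $s$ of the pencil of parabolas.

This pencil can be deformed to the pencil $y=\text{const}$ through pencils transverse to the tangent cone, since only finitely many complex directions are excluded. The $k$ lassos and the braid are carried along. For the vertical pencil, the monodromy around $y(s)$ fixes $\sigma$. It is a product of braids on disjoint blocks of consecutive components, and $\beta$ is one of them. So $\beta$ fixes its block, as claimed.

It follows that the Stokes structure on $\cF$ is single-valued on the universal cover of $W-H'$, away from the preimage of $Z$. We lift the contractible set $\{c=3\}$ to this cover through $\omega_0$.

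\emph{Step 4: matching subcategories.} Let $(x,\tau)$ be outside the discriminant of $H'$ and the projection of $H'\cap Z$. Let $\gamma$ be a path in the $c$-line from $3$ to a point of $H'$. As $c$ approaches the end of $\gamma$, two points of $C_\omega\cap H$ come together. Reach them by consecutive paths with a common tail. Let $\cK_\gamma\subset\cF$ consist of the objects in the span of these two components that are killed by $S_\cF$.

Since the decomposition is directed, $\cK_\gamma$ is orthogonal on both sides to all the other components. It is therefore unchanged when the pair is mutated through them, and so it does not depend on the distinguished system. By step 3, $\cK_\gamma$ is locally constant as $(x,\tau,\gamma)$ varies, even when $\gamma$ crosses $Z$. Define
$$\Phi'_\gamma=\{a\in\cC:(a,a,\mathrm{id})\in\cK_\gamma\}.$$

Let us compute this at the base point. The points that come together are the two lifts of the end of $\gamma$, and they do so along the preimage of $\gamma$. In the first half of $C_{\omega_0}$ use a system in which $\gamma$ is last, and in the second half use one in which $\gamma$ is first. The two components are then the two copies of $\Phi_\gamma$. They span the triples $(a,a',\phi)$ with $a,a'\in\Phi_\gamma$. Hence $\Phi'_\gamma=\Phi_\gamma$.

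Thus $\Phi'$ is a single-valued continuation of $\sigma(x_0)$ over $P'\times\widetilde D$. A small loop around $\tau=0$ at $x=x_0$ gives the trivial braid. So $\Phi'$ descends to a Stokes family over $P'\times\{|\tau|<\tau_0\}$. It agrees with $\sigma$ at $(x_0,0)$, and therefore along $\tau=0$.
\end{proof}

\subsection{Proof of theorem \ref{propagation}}

The germs of $\Sigma'$ and $\Sigma$ at corresponding points have the same degree. So pullback is fully faithful on stalks, and we must show that a germ $\sigma$ of a Stokes family over $B'$ extends to $B$. Locally $B'$ contains an $n$-dimensional test family. It is enough to extend from that one, so we assume $\dim B'=n$. Then $B'$ is a submanifold of $B$.

The function $f|_{B'}$ generates a symplectic identification, up to sign, of a germ of $T^*X$ with a germ of $T^*B'$. Use coordinates $(y,\eta)$ on $T^*B'$. Then $\Lambda$ becomes $\Sigma'$, embedded by $\eta=\partial_yt$. After subtracting an affine function from $t$, our point is $y=\eta=t=0$.

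The graph of $df_b$ becomes $L_b=\{y=\partial_\eta h_b(\eta)\}$. Here $h_b$ is defined for $|\eta|<2r$, say, and $h_b(\eta)=b\cdot\eta$ for $b\in B'$. Up to translation, the spectrum at $b\in B$ is the set of values of
\begin{equation}\label{values}
t-y\cdot\eta+h_b(\eta)\quad\text{on } \Sigma'\cap L_b.
\end{equation}
By proposition \ref{flow}, $\sigma$ extends to a family $\sigma_\tau$ on $\Theta_\tau\Sigma'$, over a fixed neighborhood of $0$ and for small $\tau$.

Fix a small $\epsilon>0$ and write $w=y-\epsilon\eta$. For $b$ close enough to $0$, the part of $L_b$ over $|w|<\epsilon r$ has the equation
$$\eta=-w/\epsilon-\partial_wR_b(w),$$
where $R_0=0$, and $R_b(w)=-b\cdot w/\epsilon$ for $b\in B'$. Take the family $\sigma_{-\epsilon}$ over $|w|<\epsilon r$, add $R_b(w)$ to its spectrum, and flow for time $\epsilon$.

Proposition \ref{flow} allows this. Over $|w|<\epsilon r$ we have $y=O(\epsilon)$, so the covectors are $o(1)$ and the values are $o(\epsilon)$ as $\epsilon\to0$. Choose $\delta=o(1)$ so that they are at most $\delta/2$ and $\epsilon\delta/2$. Divide $w$ by $\epsilon$ and the values by $\epsilon\delta$. The polydisk is now fixed, the bounds of the proposition hold for $b$ near $0$, and the required time has become $\delta$.

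We obtain a Stokes family in variables $(x,\tau,b)$. The points over $(x,\tau)=(0,\epsilon)$ satisfy $w+\epsilon(\eta+\partial_wR_b)=0$, so they are those of $\Sigma'\cap L_b$. Their values are
$$t-\epsilon\,\eta\cdot\eta/2+R_b(w)+w\cdot w/2\epsilon.$$
The difference between this and \eqref{values} has differential $\eta\cdot(dy-dw-\epsilon\,d\eta)=0$ on $L_b$. So restricting to $(0,\epsilon)$ gives a Stokes family over $B$ with the required spectrum.

For $b\in B'$, our family has the same spectrum as $\sigma_{\tau-\epsilon}(x+\tau b/\epsilon)$, up to translation. The two agree at $\tau=0$, hence everywhere. At $(x,\tau)=(0,\epsilon)$ this says that we have extended $\sigma$. \qed

\section{Independence of the test function}\label{sec-ind}

In this section we prove that $\cS_\Sigma$ is locally constant along the fibers of $\rho$. After translating $\Lambda$ we may assume that $X\subset\C^n$ and that $p$ is the origin of $T^*\C^n$. All germs then lie in $\fm^2$, where $\fm$ is the maximal ideal at $0$.

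Let $(f_s)_{s\in M}$ be a holomorphic family of isolated germs. The functions $f_s(x)+\eta\cdot x$ form a test family whose critical set contains $M$. Let $\cS^M$ be the restriction of its stack to $M$. This is constructible. By theorem \ref{propagation} it commutes with pullback in $M$. It can also be computed from any other test family containing the $f_s$: add linear functions to that family to get one containing both.

\subsection{Determinacy and stabilization}

Let $I_f$ be the restriction of the ideal of $\Lambda$ to the graph of $df$, and let $\mu(f)$ be its colength. Then $f$ is isolated exactly when $\mu(f)$ is finite, and in that case $I_f\supset\fm^{\mu(f)}$. The condition $\mu(f)\leq\mu$ is Zariski open on any finite-dimensional affine space of germs.

\begin{lemma}\label{det}
Let $\mu(f)\leq\mu$ and $h\in\fm^{\mu+2}$. Then $\mu(f+sh)=\mu(f)$, and the stack of the family $f+sh$ is locally constant. Consequently two families with $\mu(f_s)\leq\mu$ that agree modulo $\fm^{\mu+2}$ have equivalent stacks.
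\end{lemma}

\begin{proof}
We use Moser's method. Put $f_s=f+sh$. We have $I_{f_s}+\fm^{\mu+1}=I_f$, so $I_{f_s}=I_f$ by Nakayama's lemma. The same holds with $s$ as a local parameter. So near any $s_0$ we can write $h(x)=k_s(x,df_s(x))$, where $k_s$ lies in $\fm^2$ times the ideal of $\Lambda$.

With the appropriate sign, the Hamiltonian flow of $k_s$ fixes $p$, preserves $\Lambda$, and carries the graph of $df_{s_0}$ to that of $df_s$. It carries the graphs of $df_{s_0}+\eta$ to the graphs of a test family in $(s,\eta)$. The spectrum of this family is independent of $s$ up to translation, which proves local constancy.

For the last claim, interpolate linearly between the two families. A stack on $M\times\R$ that is locally constant on each line $\{s\}\times\R$ is pulled back from $M$ \cite[\S A.2]{Lu}.
\end{proof}

Let $\Lambda^+\subset T^*(X\times\C^n)$ be the product of $\Lambda$ with the zero section. Germs $F(x,y)$ will always be tested against $\Lambda^+$. If the Hessian of $F$ in $y$ is nondegenerate, let $\overline F(x)$ be the critical value of $F(x,-)$.

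\begin{lemma}\label{stab}
\begin{enumerate}
\item A family of germs $F$ with nondegenerate Hessian in $y$ has the same stack as the family $\overline F$.
\item Let $f(x)$ be isolated and let $g=\sum y_j^k$ with $k\geq3$. Let $Q(y)\in\fm^2$ be a small polynomial of degree less than $k$ with nondegenerate Hessian. Then $f+g\gen f+g+Q$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Eliminating $y$ from $F+\eta\cdot x+\zeta\cdot y$ changes neither the critical set nor the function $t$. The result is a test family containing the germs $\overline F$.

(2) Use the test family $f(x)+\eta\cdot x+g'(y)$, where $g'$ runs over polynomials of degree at most $k$. The points with $\eta=x=0$ and $dg'(y)=0$ form a manifold. Those where $y$ is a nondegenerate critical point form the complement of a hypersurface. The stack is locally constant on this complement, since there $g'$ only translates the spectrum. So it is enough to check the claim at one such point near $(g,0)$. Take $g'=\sum(y_j^k-a_jy_j)$ with $1\gg|a_1|\gg\dots\gg|a_n|>0$, and apply proposition \ref{power} $n$ times.
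\end{proof}

\subsection{Local constancy}

\begin{theorem}\label{const}
For every family of isolated germs, $\cS^M$ is locally constant.
\end{theorem}

\begin{proof}
Fix an isolated germ $f_0$, and put $k=\mu(f_0)+2$. Let $\mathsf P$ be the space of polynomials in $x$ with terms of degrees $2,\ldots,k-1$. Let $O$ be a small ball around $f_0$ in $f_0+\mathsf P$. By lemma \ref{det}, the stack of a family is pulled back from $\cS^O$ wherever its germs lie in $O$ modulo $\fm^k$. So it is enough to treat $O$.

Call a point of a family \emph{regular} if the stack is locally constant near it. By constructibility the regular points of a small ball form a connected dense open set. So whether $q\gen q'$ is an equivalence does not depend on the regular point $q'$ near $q$. We will show, for each $f\in O$, that the functor from $f$ to a nearby regular point is an equivalence. This suffices: for any $f_1$ near $f$, choose a regular $f_2$ near $f_1$ and apply two-out-of-three to $f\gen f_1\gen f_2$.

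Put $g=\sum y_j^k$. We work in the family of perturbations of $f+g$ by polynomials in $(x,y)$ with terms of degrees $2,\ldots,k-1$. Make three choices, each much smaller than the one before:
\begin{itemize}
\item $\varphi\in\mathsf P$ with nondegenerate Hessian, such that $f'=f-\varphi$ is regular;
\item a number $\epsilon\neq0$;
\item $\psi\in\mathsf P$ such that $f+\psi$ is regular.
\end{itemize}
Define
$$F_s(x,y)=f(x)-\varphi(sx+\epsilon y)+g(y).$$
The Hessian in $y$ is nondegenerate. At $y=-sx/\epsilon$ the function $F_s-f$ vanishes to order $k$ in $x$, and its gradient in $y$ vanishes to order $k-1$. Therefore
\begin{equation}\label{cong}
\overline{F_s}\equiv f\pmod{\fm^k}.
\end{equation}
Also $F_1$ tends to $f'+g$ as $\epsilon\to0$. So we have three composable functors
$$f+g\ \gen\ f'+g\ \gen\ F_1\ \gen\ F_1+\psi.$$

The composite of the first two is an equivalence. Indeed, the path $F_s$, $0\leq s\leq1$, stays near $f+g$. The stack is constant along it by \eqref{cong} and lemmas \ref{det} and \ref{stab}(1). And $f+g\gen F_0=f+g-\varphi(\epsilon y)$ is an equivalence by lemma \ref{stab}(2).

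The composite of the last two is an equivalence. Indeed, $F_1+\psi$ is regular by the same lemmas, because $f+\psi$ is. For $Q$ as in lemma \ref{stab}(2), the point $f'+g+Q$ is regular because $f'$ is. Both are near $f'+g$, and $f'+g\gen f'+g+Q$ is an equivalence.

Hence all three functors are equivalences. By \eqref{cong} and the same lemmas, the third is identified with $f\gen f+\psi$.
\end{proof}

\section{Perverse schobers}

In this section we descend the stacks $\cS_\Sigma$ to $\Lambda$, take Grothendieck groups, and prove the main theorem.

\subsection{Descent}

Let $O\subset X$ be a connected open set that embeds in $\C^n$. Consider the finite-dimensional spaces $E$ of holomorphic functions on $O$ that separate points and tangent vectors. They form a filtered poset of test families. Write $\rho_E:\Sigma_E\to\Lambda|_O$ and $\cS_E$ for their critical sets and stacks.

\begin{lemma}\label{contr}
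For each $p\in\Lambda|_O$, the homotopy colimit over $E$ of the fibers $\rho_E^{-1}(p)$ is contractible.
\end{lemma}

\begin{proof}
This is a form of the classical principle that nonisolated singularities have infinite codimension. Center the coordinates at the point under $p$.

First, any germ $f$ with $df(0)=p$ becomes isolated after adding a generic homogeneous polynomial $g$ of any given degree $N\geq2$. For $x\neq0$ the map $g\mapsto dg(x)$ is surjective. So the pairs $(g,x)$ with $x\neq0$ and $d(f+g)(x)\in\Lambda$ form a variety of the same dimension as the space of $g$. For generic $g$ the analytic set $\{x:d(f+g)(x)\in\Lambda\}$ is therefore countable, hence discrete.

Now let $A=\{f\in E:df(0)=p\}$. The fiber $\rho_E^{-1}(p)$ is the set of isolated germs in $A$. By noetherianity $\mu$ is bounded on it, say by $N-2$. Choose a polynomial $g\in\fm^N$ for which the Zariski closed set of $f\in A$ with $f+g$ not isolated is minimal. This set is empty. Otherwise we could add a term of very high degree that makes one more germ isolated, and by lemma \ref{det} the isolated ones would stay so.

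The homotopy $f+sg$ takes $\rho_E^{-1}(p)$ through isolated germs into the contractible set $A+g$. So the map to the fiber for $E+\C g$ is null-homotopic, and that fiber is nonempty.
\end{proof}

\begin{proposition}\label{descent}
Put $\Sch^O=\varprojlim_E\rho_{E*}\cS_E$. Then $\rho_E^*\Sch^O\to\cS_E$ is an equivalence for every $E$.
\end{proposition}

\begin{proof}
By theorem \ref{propagation} the $\cS_E$ are compatible under pullback, and by theorem \ref{const} they are locally constant on fibers. We show that $\rho^*=(\rho_E^*)$ is an equivalence from stacks on $\Lambda|_O$ to systems with these two properties. Regarding $\infty$-categories as complete Segal spaces, we may work with sheaves of spaces.

Since $\rho_E$ is a topological submersion, $\rho_E^*$ has a left adjoint $\rho_{E\sharp}$ that commutes with base change \cite{Vo}. So $\rho^*$ has the left adjoint $\varinjlim_E\rho_{E\sharp}$, and the unit and counit may be tested over one point $p$. There our systems are local systems on the homotopy colimit of the fibers, which is contractible by lemma \ref{contr}. The inverse of $\rho^*$ is also its right adjoint, namely $\varprojlim_E\rho_{E*}$.
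\end{proof}

For $O'\subset O$, keeping only the spaces $E$ that come from $O$ defines a morphism $\Sch^{O'}\to\Sch^O|_{O'}$. These morphisms are transitive, and they are equivalences by the proposition.

\begin{definition}
The stack $\Sch_\Lambda$ of \emph{microlocal perverse schobers} is obtained by gluing the $\Sch^O$. If $\Lambda$ is conic and contains the zero section, a \emph{perverse schober} on $X$ with singular support in $\Lambda$ is a section of $\Sch_\Lambda|_X$.
\end{definition}

No coordinates or other choices enter this definition.

\subsection{Grothendieck groups}

\begin{proposition}\label{kzero}
Let $\Lambda$ be conic and contain the zero section. There is a morphism $K_0:\Sch_\Lambda|_X\to\Perv_\Lambda$ to the stack of perverse sheaves with singular support in $\Lambda$. The Morse groups of the image are the Grothendieck groups of the vanishing categories of Morse functions.
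\end{proposition}

\begin{proof}
We use the microlocal theory of \cite{KaS}. Let $s$ be the coordinate on $\R$. Embed $\Sigma_E$ in the cosphere bundle of $E\times\R$ by sending $(b,x)$ to the covector $ds-\im\partial_bf(b,x)$ at $(b,\im t)$. Let $\mu_E$ be the stack on $\Sigma_E$ of microlocalized complexes with microsupport in $\Sigma_E$.

For $E'\subset E$, microlocal inverse image \cite[Proposition 6.1.9]{KaS} maps $\mu_E|_{\Sigma_{E'}}$ to $\mu_{E'}$. It is ordinary inverse image on any noncharacteristic representative whose microsupport has no other covector with the same restriction to $E'\times\R$. Both kinds of complexes used below are such representatives, because $E'$ separates points.

\emph{From categories to $\mu_E$.} Let $V$ be a patch and $\cC\in\bS(V)$. The components of height greater than $s$ span a subcategory $\cC_{>s}(b)$. By (S1) it is defined for all $b$, and it is locally constant where $s$ is not a height. The groups $K_0(\cC_{>s}(b))$ are the stalks of a subsheaf $G$ of the constant sheaf $K_0(\cC)$ on $\pi(V)\times\R$.

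Suppose $V_b$ is a single point $q$. Near $(b,\im t(q))$ these subgroups increase in every direction on which the covector of $q$ is negative, uniformly on closed cones of such directions. So the microsupport of $G$ at this point lies in the ray of that covector \cite[Proposition 5.2.3]{KaS}.

For general $b$, order $V_b$ by height and then by real part. As in lemma \ref{arrows}(1), this gives a local filtration of $G$ whose quotients are the sheaves of small patches around the points of $V_b$. So $G$ has microsupport in $V$. The same filtration shows that an arrow changes $G$ by a subsheaf and a quotient with no microsupport on $V'$. We obtain morphisms $\cS_E\to\mu_E$, compatible with pullback.

\emph{From sheaves to $\mu_E$.} For a complex $F$ on $O$, integrate $F\otimes\Z_{\{s\geq\im f\}}$ with compact supports over a relatively compact neighborhood of $x$. The result is microlocally independent of the neighborhood, since $\partial_bf$ determines $x$. This construction commutes with pullback by base change.

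For an $n$-dimensional test family it is a quantized contact transformation, once $X$ is embedded in $X\times\R$. For a larger family it is the same with parameters. By \cite[\S6.6 and Theorem 7.2.1]{KaS}, at a point of $\Sigma_E$ over the zero section it identifies the stalk of $\mu_E$ with the germs of complexes on $X$ with microsupport in $\Lambda$.

At a Morse point this identification takes the Morse group of $F$ to the microstalk of the transform, up to a fixed shift. The microstalk of $G$ there is $K_0$ of one component, in a fixed degree. So after a fixed shift $G$ corresponds to a perverse sheaf \cite[Theorems 8.5.5 and 10.3.12]{KaS}. We thus have compatible morphisms $\cS_E\to\rho_E^*\Perv_\Lambda$ over the zero section. They descend by the proof of proposition \ref{descent}, and they are compatible with shrinking $O$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{final}
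The stack $\Sch_\Lambda$ is constructible. Its stalk at $p$ is equivalent to $\bS(\Lambda,f)$ for every germ $f$ isolated at $p$. When $\Lambda$ is conic and contains the zero section, $K_0$ takes perverse schobers to perverse sheaves.
\end{theorem}

\begin{proof}
Choose $O$ on which $f$ is defined, and $E$ containing $f$ and the linear functions. By proposition \ref{descent} and theorem \ref{propagation}, the pullback of $\Sch_\Lambda$ to the critical set $\Sigma$ of the family $f+\eta$ is $\cS_\Sigma$. This identifies the stalk. For this family $\rho$ is a local isomorphism, so constructibility follows from proposition \ref{constr}. The last statement is proposition \ref{kzero}.
\end{proof}

A hypersurface germ $H\subset\C^n\times\C$ is in \emph{generic position} if its conormal variety meets the cotangent fiber at $0$ only in $\C\,dt$. It is then a germ of a spectrum. Let $\bS^T(H)$ be the $\infty$-category of Stokes families together with an autoequivalence $T$ such that $T\Phi_\gamma=\Phi_\gamma^{\perp\perp}$ for all $\gamma$. In our conventions this is the categorified Gelfand--MacPherson--Vilonen construction of \cite{Ok}.

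\begin{corollary}\label{contact}
\begin{enumerate}
\item Up to equivalence, $\bS(\Lambda,f)$ depends only on the germ $(\Lambda,p)$ up to symplectomorphism.
\item Let $H$ and $H'$ be in generic position, with conormal varieties related by a contact transformation. Then $\bS(H)\simeq\bS(H')$ and $\bS^T(H)\simeq\bS^T(H')$. In particular this holds for a plane curve germ in generic position with no linear branch, and its dual curve.
\end{enumerate}
\end{corollary}

\begin{proof}
Consider two germs of Lagrangian fibrations, both finite on $\Lambda$. Choose Darboux coordinates whose cotangent fibers are transverse to both. The fibers of each fibration are then the graphs of a test family, so by theorem \ref{final} their spectra have equivalent $\infty$-categories of Stokes families. This proves (1).

For (2), let $\theta$ be the coordinate dual to $t$. The fibration $(x,\theta)$ of $T^*(\C^n\times\C)$ is finite on the conormal variety near $dt$. Its spectrum is $\theta\cdot H_x$ with $\theta$ near $1$, which has the same braid monodromy as $H$. So $\bS(H)\simeq\bS(H')$.

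This equivalence is a finite zigzag of pullbacks and functors $q\gen q'$. Each of the latter passes to a cluster, as in the proof of lemma \ref{arrows}(2). The full twist is the product of the full twist inside the cluster and a braid that moves the cluster as a block. The second factor acts by a mutation equivalence, which is natural by (S3). So every functor in the zigzag commutes with the full twist up to natural isomorphism. By (S2), $\bS^T(H)$ consists of the fixed points of the full twist on $\bS(H)$, and the second equivalence follows.
\end{proof}

\begin{remark}
All the functors above commute with $\Fun(K,-)$ for any $\infty$-category $K$. So they are also equivalences of $(\infty,2)$-categories when noninvertible natural transformations are allowed. The proofs apply as well to presentable linear categories, which are used in \cite{Ok}. Theorem \ref{propagation} concerns only the underlying subcategories, and the other steps use only $\cC^{[r]}$ and admissible subquotients.
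\end{remark}

\appendix

\section{Mutations and spherical functors}\label{app}

This appendix collects the category theory used above. Its contents are mostly known in some form; see \cite{BK,HLS,KSS,DKS}.

\subsection{Mutable decompositions}

Subcategories are full, stable and closed under isomorphism, and $\Hom$ denotes the mapping spectrum. We put $\Phi^\perp=\{x:\Hom(\Phi,x)=0\}$. Superscripts $L$ and $R$ denote adjoints. A decomposition $\cC=\langle\Phi_1,\ldots,\Phi_m\rangle$ is a generating sequence of subcategories, possibly zero, with $\Hom(\Phi_j,\Phi_i)=0$ for $j>i$. Write $\iota_i$ for the inclusions.

The mutation $s_i$ replaces $(\Phi_i,\Phi_{i+1})$ by the pair $(\Phi',\Phi_i)$ with the same span. Here $\Phi'$ is the image of the fully faithful functor
$$b\mapsto\cone(\iota_i\iota_i^Rb\to b),\qquad b\in\Phi_{i+1}.$$
The inverse $s_i^{-1}$ is dual. A decomposition is \emph{mutable} if all its iterated mutations exist. The $s_i$ then define an action of $\Br_m$ \cite{BK}. A braid that moves a block of consecutive components acts by mutation of the block.

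\begin{lemma}\label{mutable}
A decomposition is mutable if and only if each $\iota_i$ has left and right adjoints of all orders.
\end{lemma}

\begin{proof}
Functors with adjoints of all orders are closed under composites, cones and adjoints. So the condition is sufficient, by the formula for mutations. Conversely, if $\Phi$ is a component of a mutable decomposition, then any two consecutive iterated orthogonals of $\Phi$ decompose $\cC$. The functor $\cC\to\cC/\Phi^\perp$ is right adjoint to the inclusion of $\Phi$ and left adjoint to the inclusion of $\Phi^{\perp\perp}$. Now iterate in both directions.
\end{proof}

\subsection{Directed decompositions}

Let $F:\Phi\to\Psi$ have both adjoints. Put $T_F=\cone(FF^R\to\mathrm{id})$ and $C_F=\cone(\mathrm{id}\to F^RF)$. Consider four conditions: $T_F$ is an equivalence; $C_F$ is an equivalence; the canonical map $F^LT_F\to F^R[1]$ is invertible; the canonical map $F^R\to C_FF^L$ is invertible. Any two of them imply the others \cite{AL,Ch}, and $F$ is then called \emph{spherical}.

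Let $\Sph(\Psi)$ be the collection of spherical functors to $\Psi$, up to isomorphism and equivalence of the source. We have $T_FF\simeq FC_F[1]$, and $T_{GF}\simeq GT_FG^{-1}$ for any autoequivalence $G$. So $F*F'=T_FF'$ makes $\Sph(\Psi)$ a quandle.

\begin{definition}
A decomposition of $\cC$ is \emph{directed} over $S:\cC\to\Psi$ if each $F_i=S\iota_i$ is spherical, and $\Hom(a,b)\to\Hom(Sa,Sb)$ is invertible for $a\in\Phi_i$ and $b\in\Phi_j$ with $i<j$.
\end{definition}

\begin{lemma}\label{directed}
\begin{enumerate}
\item A category with a directed decomposition is determined up to equivalence by the tuple $(F_1,\ldots,F_m)$ in $\Sph(\Psi)$.
\item A directed decomposition is mutable, and its mutations are directed. The mutation $s_i$ replaces $(F_i,F_{i+1})$ by $(F_i*F_{i+1},F_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An object of $\langle\mathcal A,\Phi_m\rangle$ is the fiber of a map $a\to b[1]$ with $a\in\mathcal A$ and $b\in\Phi_m$. So $\cC$ is the category of triples $(a,b,Sa\to F_mb[1])$, and $S$ takes a triple to the fiber. Use induction on $m$.

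(2) On $\Phi_{i+1}$ the functor $\iota_i^R$ is $F_i^RF_{i+1}$. So $s_i$ exists, and $S$ takes the mutation $b'$ of $b$ to $T_{F_i}F_{i+1}b$. For $a\in\Phi_i$, the map $\Hom(b',a)\to\Hom(Sb',Sa)$ is
$$\Hom(F_i^RF_{i+1}b[1],a)\to\Hom(F_i^LT_{F_i}F_{i+1}b,a),$$
which is invertible because $F_i$ is spherical. The conditions involving other components depend only on the span of the pair. The argument for $s_i^{-1}$ is dual.
\end{proof}

The last lemma combines a graded form of Segal's square-zero extension \cite{Sg} with an argument from \cite{HLS}.

\begin{lemma}\label{lift}
Let $\widetilde\cC=\bigoplus_{n\in\Z}\cC$. For a mutable decomposition $\sigma$ of $\cC$, let $\widetilde\sigma$ be the decomposition of $\widetilde\cC$ given on the $n$th summand by the $n$th full twist of $\sigma$. Then $\sigma\mapsto\widetilde\sigma$ commutes with mutations, and there is a functor $S:\widetilde\cC\to\Psi$, independent of $\sigma$, over which $\widetilde\sigma$ is directed.
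\end{lemma}

\begin{proof}
The first claim holds because the full twist is central. Let $\Psi$ be the category of sequences $\dots\to x_n\to x_{n+1}\to\cdots$ in $\cC$ with finitely many nonzero terms. Let $S$ send an object of the $n$th summand to the sequence concentrated at $n$. Then
$$(S^Lx)_{n+1}=\cone(x_n\to x_{n+1}),\qquad (S^Rx)_n=(S^Lx)_{n+1}[-1].$$
In particular
$$\Hom(Sa,Sb)=\Hom(a,b)\oplus\bigoplus_n\Hom(a_n,b_{n+1})[-1].$$
For $i<j$ we have $\Phi_i\subset\Phi_j^\perp$, so $\Hom(\Phi_i,\Phi_j^{\perp\perp})=0$. Thus the extra terms vanish from the $i$th component of $\widetilde\sigma$ to the $j$th.

Let $F$ be the restriction of $S$ to a component $\bigoplus\Phi^{(n)}$, where $\Phi^{(n+1)}=(\Phi^{(n)})^{\perp\perp}$. Let $\iota_n$ be the inclusion of $\Phi^{(n)}$ in $\cC$. Then $C_F$ is the sum of the functors $\iota_n^R\iota_{n+1}[-1]$. These are equivalences, since both $\Phi^{(n)}$ and $\Phi^{(n+1)}$ are equivalent to $\cC/(\Phi^{(n)})^\perp$. The canonical map $F^R\to C_FF^L$ is, in degree $n$, the map
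$$\iota_n^R\to\iota_n^R\iota_{n+1}\iota_{n+1}^L$$
evaluated on $(S^Rx)_n$. It is invertible because the fiber of $\mathrm{id}\to\iota_{n+1}\iota_{n+1}^L$ takes values in $(\Phi^{(n)})^\perp$. So $F$ is spherical.
\end{proof}

\end{document}
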